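\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\ve}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}^2}
\newcommand{\hsum}{\mathop{\sum\nolimits^{h}}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Symmetric square $L$-functions on the critical line]{The shifted second moment of symmetric square $L$-functions on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

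\begin{abstract}
We establish an asymptotic formula for the harmonic second moment of the symmetric square $L$-functions of newforms of fixed weight and large prime level $q$, at every fixed point of the critical line. The formula allows two independent shifts and has error term $O((\log q)^{1/2+\ve})$. The best result in the literature is the upper bound $O(q^\ve)$ of Iwaniec and Michel. Away from the central point the moment has order $\log q$. At the central point we obtain every term of the conjectured cubic polynomial except the constant one. The proof uses the recently proved Riemann hypothesis for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Among families of $L$-functions of degree three, the symmetric squares of modular forms have received particular attention, partly because their values on the critical line govern the distribution of mass of those forms. We study this family in the level aspect. Fix an even integer $k\ge2$, let $q$ be a large prime, and let $f$ run over the normalized newforms of weight $k$ for $\Gamma_0(q)$, with Hecke eigenvalues $\lambda_f(n)$. For $\Re s>1$ we have
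\[
L(s,\sym f)=(1-q^{-2s})\zeta(2s)\sum_{n\ge1}\frac{\lambda_f(n^2)}{n^s}.
\]
We use the harmonic average
\[
\hsum_f a_f=\sum_f\omega_fa_f,\qquad \omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}=\frac{2\pi^2}{(k-1)qL(1,\sym f)}.
\]
For fixed real $\tau\neq0$, the moment conjectures of J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith \cite{CFKRS05} predict that
\begin{equation}\label{conj}
\hsum_f|L(\tfrac12+i\tau,\sym f)|^2\sim2|\zeta(1+2i\tau)|^2\log q .
\end{equation}
For $\tau=0$ they predict a cubic polynomial in $\log q$.

In 2001, H. Iwaniec and P. Michel \cite{IM01} showed that the left side of \eqref{conj} is $O(q^\ve)$ for every fixed $\tau$, and did so for all square-free levels. Their bound is exactly as strong as the convexity bound for a single $L$-function, and a recent paper of Z. Liu \cite{LiuZ26} still records an asymptotic formula as unknown. More is known for some neighbouring families. V. Blomer \cite{Blo08} evaluated the second moment at the central point for forms of prime level with real primitive nebentypus. In level one, R. Khan \cite{Kha10} evaluated it after an extra average over the weight. R. Khan and M. P. Young \cite{KY23} obtained upper bounds of Lindel\"of strength for Maa{\ss} forms in short spectral intervals.

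The purpose of this paper is to prove \eqref{conj}, together with a version in which the two $L$-functions are shifted independently. Put
\[
\mG(u)=\pi^{-\frac{3u}2}\,\Gamma\Big(\frac u2+\frac34\Big)\Gamma\Big(\frac{u+k}2-\frac14\Big)\Gamma\Big(\frac{u+k}2+\frac14\Big)
\]
and
\[
\Lambda_f(u)=q^u\mG(u)L(\tfrac12+u,\sym f).
\]
By the work of G. Shimura \cite{Shi75} and of S. Gelbart and H. Jacquet \cite{GJ78} (see also \cite{IM01}), the function $\Lambda_f$ is entire and even, and it decays rapidly in vertical strips. In particular it is real on the imaginary axis. The conjectured main term for the average of $\Lambda_f(\alpha)\Lambda_f(\beta)$ is
\[
\mathfrak M(\alpha,\beta)=\mathcal X(\alpha,\beta)+\mathcal X(\alpha,-\beta)+\mathcal X(-\alpha,\beta)+\mathcal X(-\alpha,-\beta),
\]
where
\[
\mathcal X(\alpha,\beta)=q^{\alpha+\beta}\mG(\alpha)\mG(\beta)\zeta(1+2\alpha)\zeta(1+2\beta)\zeta(1+\alpha+\beta).
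\]
The simple poles along $\alpha=0$, $\beta=0$ and $\alpha=\pm\beta$ cancel in pairs, so $\mathfrak M$ is holomorphic for $|\Re\alpha|,|\Re\beta|<1$.

\subsection{Main results}
Our first theorem treats the shifted moment.

\begin{theorem}\label{thmshift}
Fix an even $k\ge2$ and $T>0$. For primes $q$ and purely imaginary $\alpha,\beta$ with $|\alpha|,|\beta|\le T$, we have
\[
\hsum_f\Lambda_f(\alpha)\Lambda_f(\beta)=\mathfrak M(\alpha,\beta)+O_{k,T,\ve}\big((\log q)^{\frac12+\ve}\big).
\]
\end{theorem}

Taking equal shifts gives the second moment at any point of the critical line.

\begin{theorem}\label{thmline}
Fix an even $k\ge2$ and a real $\tau\ne0$. For primes $q$, we have
\begin{equation}\label{offcentre}
\hsum_f|L(\tfrac12+i\tau,\sym f)|^2=2|\zeta(1+2i\tau)|^2\log q+O_{k,\tau,\ve}\big((\log q)^{\frac12+\ve}\big)
\end{equation}
and
\begin{equation}\label{centre}
\hsum_fL(\tfrac12,\sym f)^2=\tfrac13Q^3+\gamma_0Q^2-2\gamma_1Q+O_{k,\ve}\big((\log q)^{\frac12+\ve}\big).
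\end{equation}
Here $Q=\log q+2\gamma_0+\mG'(0)/\mG(0)$, and $\gamma_0,\gamma_1$ are the Stieltjes constants, so that $\zeta(1+z)=z^{-1}+\gamma_0-\gamma_1z+\cdots$.
\end{theorem}

\begin{remark}
Some comments on the scope of these theorems are in order.
\begin{itemize}
\item We use the Riemann hypothesis for Dirichlet $L$-functions, proved by L. Alp\"oge with Claude \cite{Alp26} and formally verified in Lean; see W. D. Banks \cite[Theorem 1.1]{Ban26} and B. Liu \cite{LiuB26}. It is needed only for real characters, and it enters only through Lemma \ref{lemRH}. We assume nothing about the zeros of $L(s,\sym f)$.
\item The main term in \eqref{offcentre} is smaller than that in \eqref{centre} by a factor $(\log q)^2$. An error $O((\log q)^{1+\ve})$ would give the first two terms of \eqref{centre}, but no asymptotic formula at any other point of the line.
\item The error term does not detect the constant term of the conjecture, and it does not give a subconvex bound. We do not remove the harmonic weights, and we do not treat composite levels.
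\end{itemize}
\end{remark}

After the Petersson formula, we apply Poisson summation in one variable. This produces the coefficients of D. Zagier's $L$-series \cite{Zag77}, as in the work of O. Balkanova and D. Frolenkov \cite{BF18} on the first moment. The off-diagonal terms then become a shifted second moment of real Dirichlet $L$-functions with conductor divisible by $q$. Quadratic characters also arise in \cite{IM01} and \cite{KY23}, where they are handled by D. R. Heath-Brown's large sieve \cite{HB95}, at the cost of a factor $q^\ve$. We use instead K. Soundararajan's method \cite{Sou09} for bounding moments. The idea of shortening an approximate functional equation by a power of the logarithm, and controlling the change by shifted moments, is due to Soundararajan and Young \cite{SY10}; see also X. Li \cite{Li24}.

A direct estimate of the dual moment gives $O((\log q)^{1+\ve})$ at best, which just fails to prove \eqref{conj}. We therefore compare the off-diagonal sum with a second one, in which one variable is shortened and the other is lengthened by the same factor. The two sums have the same dual moment, and their kernels agree where that moment is largest. The second sum can be bounded using the functional equation of $\Lambda_f$.

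\subsection{Estimates for sums of Kloosterman sums}
The comparison just described is a statement about Kloosterman sums with square arguments. We prove it for a general class of test functions, since weight two requires this.

For $0<\delta\le1$, put $\kappa(x)=\min(x^2/\delta,\,x,\,x^{-1/2})$. We call a function $\phi$ on $(0,\infty)$ \emph{$\delta$-admissible} if
\begin{equation}\label{adm}
\phi(x)=e^{ix}\phi_+(x)+e^{-ix}\phi_-(x),\qquad x^j\phi_\pm^{(j)}(x)\ll_j\kappa(x)\quad(j\ge0).
\end{equation}
Let $F,G$ be smooth functions on $(0,\infty)$ with
\begin{equation}\label{FG}
y^jF^{(j)}(y),\ y^jG^{(j)}(y)\ll_{j,A}y^{-\frac18}(1+y)^{-A}\qquad(j,A\ge0),
\end{equation}
and define
\begin{equation}\label{defK}
\mK_\phi(Z_1,Z_2)=\sum_{m,n\ge1}\frac1{\sqrt{mn}}F\Big(\frac m{qZ_1}\Big)G\Big(\frac n{qZ_2}\Big)\sum_{q\mid c}\frac{S(m^2,n^2;c)}c\,\phi\Big(\frac{4\pi mn}c\Big).
\end{equation}

\begin{theorem}\label{thmK}
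Let $q$ be prime, and let $\delta,Z,Z_1,Z_2\in[q^{-1/10},q^{1/10}]$ with $\delta\le1\le Z$. If $\phi$ is $\delta$-admissible, then
\begin{equation}\label{Kbound}
\mK_\phi(Z_1,Z_2)\ll\big((Z_1Z_2)^{\frac14}+(Z_1Z_2)^{\frac12}\big)(\log q)^6
\end{equation}
and
\begin{equation}\label{Kdiff}
\mK_\phi(1,1)-\mK_\phi(Z^{-1},Z)\ll(\log q)^{\frac12+\ve}\log(2Z)\log^2(2/\delta).
\end{equation}
The implied constants depend only on $\ve$ and on those in \eqref{adm} and \eqref{FG}.
\end{theorem}

\subsection{Notation}
The letter $p$ denotes a prime, and $e(x)=e^{2\pi ix}$. The numbers $\ve>0$ and $A>0$ are arbitrarily small and arbitrarily large respectively, and need not be the same at each occurrence. Implied constants may depend on $k,T,\ve,A$, and $q$ is always large in terms of these. We fix a smooth function $W\ge0$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}W(x/2^j)=1$ for $x>0$. A dyadic number is an integral power of $2$.

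\section{Auxiliary lemmas}

\subsection{Approximate functional equation}
For purely imaginary $\alpha$ with $|\alpha|\le T$, define the real-valued functions
\begin{align*}
V_\alpha(y)&=\frac1{2\pi i}\int_{(2)}\mG(u)\zeta(1+2u)y^{-u}\frac{2u\,du}{u^2-\alpha^2},\\
P_\alpha(y)&=\mG(\alpha)\zeta(1+2\alpha)y^{-\alpha}+\mG(-\alpha)\zeta(1-2\alpha)y^{\alpha}.
\end{align*}
For $\alpha=0$ we take the limit, which is
\begin{equation}\label{P0}
P_0(y)=\mG(0)\big(\log(1/y)+2\gamma_0+\mG'(0)/\mG(0)\big).
\end{equation}
Moving the contour to $\Re u=\frac18$, or far to the right, shows that $V_\alpha$ satisfies \eqref{FG}. The function $2u\zeta(1+2u)\mG(u)$ is holomorphic for $\Re u>-\frac32$. Moving the contour to $\Re u=-\frac12$, and applying the mean value theorem to $P_\alpha$, we get
\begin{equation}\label{VP}
V_\alpha(y)=P_\alpha(y)+O(y^{\frac12}),\qquad P_\alpha(y)\ll\log(2/y)\qquad(0<y\le1),
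\end{equation}
uniformly in $\alpha$. We put
\[
B_f(\alpha;Z)=\sum_{n\ge1}\frac{\lambda_f(n^2)}{\sqrt n}V_\alpha\Big(\frac n{qZ}\Big).
\]

\begin{lemma}[Approximate functional equation]\label{lemafe}
For $1\le Z\le q^{1/10}$, we have
\[
B_f(\alpha;Z)+B_f(\alpha;Z^{-1})=(Z^\alpha+Z^{-\alpha})\Lambda_f(\alpha)+O(q^{-100}).
\]
In particular, $B_f(\alpha;1)=\Lambda_f(\alpha)+O(q^{-100})$.
\end{lemma}

\begin{proof}
Let
\[
I(Z)=\frac1{2\pi i}\int_{(2)}\Lambda_f(u)Z^u\frac{2u\,du}{u^2-\alpha^2}.
\]
We move the contour to $\Re u=-2$ and replace $u$ by $-u$. As $\Lambda_f$ is even, this gives $I(Z)+I(Z^{-1})=(Z^\alpha+Z^{-\alpha})\Lambda_f(\alpha)$. Expanding the Dirichlet series gives
\[
I(Z^{\pm1})=B_f(\alpha;Z^{\pm1})-\frac1q\sum_{n\ge1}\frac{\lambda_f(n^2)}{\sqrt n}V_\alpha(nqZ^{\mp1}),
\]
and the last sum is $O(q^{-100})$.
\end{proof}

\subsection{The Petersson formula}
Let $h=\sum a_h(n)n^{(k-1)/2}e(nz)$ run over an orthogonal basis of $S_k(\Gamma_0(q))$, and put $\omega_h=\Gamma(k-1)(4\pi)^{1-k}/\langle h,h\rangle$. The Petersson formula \cite[Chapter 14]{IK04} states that
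\begin{equation}\label{Pet}
\sum_h\omega_h\overline{a_h(m)}a_h(n)=1_{m=n}+2\pi i^k\sum_{q\mid c}\frac{S(m,n;c)}cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{equation}
By Weil's bound the sum over $c$ converges absolutely, and the case $m=n=1$ gives $\hsum_f1\ll1$. With $F=V_\alpha$ and $G=V_\beta$ in \eqref{defK}, we set
\begin{align*}
\mS(Z_1,Z_2)&=\hsum_fB_f(\alpha;Z_1)B_f(\beta;Z_2),\\
\mD(Z_1,Z_2)&=\sum_{n\ge1}\frac1nV_\alpha\Big(\frac n{qZ_1}\Big)V_\beta\Big(\frac n{qZ_2}\Big),\\
\mO(Z_1,Z_2)&=2\pi i^k\mK_{J_{k-1}}(Z_1,Z_2).
\end{align*}

\begin{lemma}\label{lemPet}
For $Z_1,Z_2\in[q^{-1/10},q^{1/10}]$, we have
\[
\mS(Z_1,Z_2)=\mD(Z_1,Z_2)+\mO(Z_1,Z_2)+O(q^{-\frac12}).
\]
\end{lemma}

\begin{proof}
By \eqref{Pet}, it suffices to bound the contribution of the oldforms. As $g$ runs over the $O(1)$ normalized eigenforms of level one, the forms
\[
g(z),\qquad q^{\frac k2}g(qz)-\frac{\lambda_g(q)\sqrt q}{q+1}g(z)
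\]
are an orthogonal basis of the old space, and each has $\omega_h\ll q^{-1}$; see \cite[Section 2]{ILS00}. For $Z\in[q^{-1/10},q^{1/10}]$ we have
\[
\sum_{n\ge1}\frac{\lambda_g(n^2)}{\sqrt n}V_\alpha\Big(\frac n{qZ}\Big)=\frac1{2\pi i}\int_{(\ve)}\mG(u)L(\tfrac12+u,\sym g)(qZ)^u\frac{2u\,du}{u^2-\alpha^2}\ll q^{\ve}.
\]
The coefficient of $q^{k/2}g(qz)$ at $n^2$ vanishes unless $n=qj$, when it equals $\sqrt q\,\lambda_g(qj^2)$. The corresponding sum for this form is therefore $\sum_j\lambda_g(qj^2)j^{-1/2}V_\alpha(j/Z)$, which is $O(1+Z)$ by Deligne's bound. Hence the oldforms contribute $O(q^{-4/5})$.
\end{proof}

\subsection{Consequences of the Riemann hypothesis}
By \cite{Alp26} (see \cite[Theorem 1.1]{Ban26}), every zero of a Dirichlet $L$-function in $0<\Re s<1$ has real part $\frac12$. We need three known consequences.

\begin{lemma}\label{lemRH}
Let $\chi$ be a real character modulo $D$, and let $t\in\mathbb R$.
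\begin{enumerate}
\item[(i)] We have $L(\frac12+it,\chi)\ll(D(1+|t|))^\ve$.
\item[(ii)] If $D=8$, $\sigma\ge1$ and $|t|\ge1$, then $L(\sigma+it,\chi)\ll\log\log(|t|+10)$.
\item[(iii)] If $\chi$ is primitive, $D>1$ and $x\ge e^2$, then
\[
\log|L(\tfrac12+it,\chi)|\le\sum_{p^j\le x}\frac{\chi(p^j)\cos(jt\log p)}{j\,p^{j(\frac12+\frac1{\log x})}}\frac{\log(x/p^j)}{\log x}+\frac{\log(D(|t|+2))}{\log x}+O(1).
\]
\end{enumerate}
\end{lemma}

Part (i) is the Lindel\"of bound \cite[Corollary 5.20]{IK04}, and part (ii) is Littlewood's bound; see \cite[Section 13.2]{MV07}. Part (iii) is the case $\lambda=1$ of V. Chandee's version \cite[Theorem 2.1]{Cha09} of an inequality from \cite{Sou09}.

\section{Outline of the treatment of the moment}\label{secoutline}

By Lemmas \ref{lemafe} and \ref{lemPet}, the moment in Theorem \ref{thmshift} is essentially $\mD(1,1)+\mO(1,1)$. In this section and in Sections \ref{secdiag}--\ref{secproof} we take
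\begin{equation}\label{defZ}
Z=(\log q)^{24}.
\end{equation}
For a function $\mathcal F(Z_1,Z_2)$, we write
\[
\nabla\mathcal F=\mathcal F(Z^{-1},Z)+\mathcal F(Z^{-1},Z^{-1})-(Z^\beta+Z^{-\beta})\mathcal F(Z^{-1},1).
\]
Since $B_f(\alpha;Z^{-1})\ll q$, Lemma \ref{lemafe} applied to the second factor of $\mS$ gives $\nabla\mS\ll q^{-99}$. By Lemma \ref{lemPet}, it follows that
\begin{equation}\label{nabla}
\nabla\mD+\nabla\mO\ll1 .
\end{equation}
This relation will bound $\mO(Z^{-1},Z)$ once its other terms are under control. The diagonal terms are treated in Section \ref{secdiag}, with the following result.

\begin{proposition}\label{propD}
We have $\mD(1,1)=\mathfrak M(\alpha,\beta)+O(1)$ and $\nabla\mD\ll\log Z$.
\end{proposition}

In Section \ref{secoff} we deduce the next proposition from Theorem \ref{thmK}.

\begin{proposition}\label{propO}
We have $\mO(Z^{-1},1)\ll1$, $\mO(Z^{-1},Z^{-1})\ll1$ and
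\[
\mO(1,1)-\mO(Z^{-1},Z)\ll(\log q)^{\frac12+\ve}.
\]
\end{proposition}

Theorems \ref{thmshift}--\ref{thmline} follow in Section \ref{secproof}. Theorem \ref{thmK} is proved in Section \ref{secK}, using only Lemma \ref{lemRH} and the results of Section \ref{secarith}.

\section{Some arithmetic sums}\label{secarith}

For an integer $\Delta\equiv0,1\pmod4$, put
\[
\rho_d(\Delta)=\#\{y\bmod2d:\ y^2\equiv\Delta\ (\mathrm{mod}\ 4d)\},\qquad\nu_c(\Delta)=\sum_{d\mid c}\mu(c/d)\rho_d(\Delta).
\]
These are multiplicative functions of $d$ and $c$. For odd $d$ we have $\rho_d(\Delta)=\#\{y\bmod d: y^2\equiv\Delta\ (\mathrm{mod}\ d)\}$, and we use this to define $\nu_c(\Delta)$ for odd $c$ and all integers $\Delta$. The following identity is well known; compare \cite{BF18}.

\begin{lemma}\label{lemcomplete}
For integers $m,t$ and $c\ge1$, we have
\[
\sum_{n\bmod c}S(m^2,n^2;c)\,e\Big(\frac{nt}c\Big)=c\,\nu_c(t^2-4m^2).
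\]
\end{lemma}

\begin{proof}
We write $S(m^2,n^2;c)$ as the sum of $e((xm^2+\bar xn^2)/c)$ over reduced residues $x$, and replace $n$ by $nx$. The left side becomes
\[
\sum_{n\bmod c}\ \sum_{\substack{x\bmod c\\(x,c)=1}}e\Big(\frac{x(n^2+tn+m^2)}c\Big)=c\sum_{d\mid c}\mu(c/d)\,\#\{n\bmod d:\ d\mid n^2+tn+m^2\}.
\]
The substitution $y=2n+t$ shows that the last count is $\rho_d(t^2-4m^2)$.
\end{proof}

\begin{lemma}\label{lemlocal}
Let $i\ge1$.
\begin{enumerate}
\item[(i)] We have $\nu_{p^i}(\Delta)=0$ unless $p^{i-1}\mid\Delta$, and $\nu_{p^i}(\Delta)\ll(\Delta,p^i)^{1/2}$ with an absolute constant.
\item[(ii)] For odd $p$ and $p\nmid w$, we have $\nu_{p^i}(w\Delta)=(\frac w{p^i})\nu_{p^i}(\Delta)$ and $\nu_p(\Delta)=(\frac\Delta p)$.
\item[(iii)] For $w\equiv1\pmod8$, we have $\nu_{2^i}(w\Delta)=\nu_{2^i}(\Delta)$.
\item[(iv)] We have $\nu_c(0)=\varphi(\sqrt c)$ if $c$ is a square, and $\nu_c(0)=0$ otherwise.
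\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$ we detect the congruence $y^2\equiv\Delta\pmod{p^i}$ by additive characters. The imprimitive characters contribute $\rho_{p^{i-1}}(\Delta)$. Evaluating the quadratic Gauss sums for the others, we obtain
\[
\nu_{p^i}(\Delta)=\epsilon\,p^{-\frac i2}\sum_{\substack{h\bmod p^i\\p\nmid h}}\leg h{p^i}e\Big(-\frac{h\Delta}{p^i}\Big),
\]
where $|\epsilon|=1$ and $\epsilon$ depends only on $p^i$. The sum is a Ramanujan sum if $i$ is even, and a Gauss sum with a character of conductor $p$ if $i$ is odd. This gives (i) for odd $p$ and the first part of (ii). The second part of (ii) is immediate from the definition.

Next, $2\rho_{2^i}(\Delta)$ is the number of square roots of $\Delta$ modulo $2^{i+2}$. This number is $O(2^{i/2})$, and it is unchanged when $\Delta$ is multiplied by the square of a $2$-adic unit. If $2^v\|\Delta$, the number of square roots of $\Delta$ modulo $2^n$ is the same for all $n\ge v+3$. Hence $\nu_{2^i}(\Delta)=0$ when $v\le i-2$. This proves (iii), and (i) for $p=2$. Finally, (iv) follows from $\rho_{p^i}(0)=p^{\lfloor i/2\rfloor}$.
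\end{proof}

For $\eta=\pm1$ and $\Re s_1,\Re s_2>1$, define
\[
\mA_c(s_1,s_2)=\sum_{\substack{a,b\ge1\\a\equiv\eta b\ (\mathrm{mod}\ 4)}}\frac{\nu_c(\eta ab)}{a^{s_1}b^{s_2}}.
\]
We omit $\eta$ from the notation. Let $c_1$ be the odd part of $c$, let $\chi_c=(\frac\cdot{c_1})$, and let $c^\sharp$ be the product of the prime powers $p^i\|c$ with $i\ge2$.

\begin{lemma}\label{lemA}
We have
\[
\mA_c(s_1,s_2)=\sum_{\psi_1,\psi_2\bmod8}E_{c,\psi_1,\psi_2}(s_1,s_2)L(s_1,\psi_1\chi_c)L(s_2,\psi_2\chi_c).
\]
Each $E_{c,\psi_1,\psi_2}$ is holomorphic for $\Re s_1,\Re s_2>0$, and it is $O((c^\sharp)^\ve)$ for $\Re s_1,\Re s_2\ge\frac12$. If $q^2\mid c$, it is $O(q^{-1/2}c^\ve)$ for $\Re s_1,\Re s_2\ge1$.
\end{lemma}

\begin{proof}
Write $c=2^jc_1$, $a=a_0a'$ and $b=b_0b'$, with $a_0b_0\mid(2c)^\infty$ and $(a'b',2c)=1$. By Lemma \ref{lemlocal}(ii),
\[
\nu_c(\eta ab)=\chi_c(a'b')\,\nu_{c_1}(\eta a_0b_0)\,\nu_{2^j}(\eta ab).
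\]
For fixed $a_0,b_0$, both the last factor and the condition $a\equiv\eta b\pmod 4$ depend only on $a',b'$ modulo $8$, by Lemma \ref{lemlocal}(iii). Expanding their product in characters modulo $8$ gives the stated formula, with
\[
E_{c,\psi_1,\psi_2}(s_1,s_2)=\sum_{a_0b_0\mid(2c)^\infty}\frac{\theta(a_0,b_0)}{a_0^{s_1}b_0^{s_2}}.
\]
Here $|\theta(a_0,b_0)|$ is at most the largest value of $|\nu_c(\eta ab)|$ over the pairs $(a,b)$ with these $a_0,b_0$.

Thus $\sum|\theta(a_0,b_0)|(a_0b_0)^{-1/2}$ is bounded by a product over the primes $p\mid2c$. By Lemma \ref{lemlocal}, an odd prime $p\|c$ contributes $1$, and the prime $2$ contributes $O(1)$ if $j\le1$. A prime with $p^i\|c$ and $i\ge2$ contributes
\[
\ll\sum_{v\ge i-1}(v+1)p^{\frac12\min(v,i)-\frac v2}\ll i.
\]
The product is therefore $O((c^\sharp)^\ve)$. If $q^2\mid c$, then $\theta(a_0,b_0)=0$ unless $q\mid a_0b_0$, and in that case $(a_0b_0)^{-1}\le q^{-1/2}(a_0b_0)^{-1/2}$. This gives the last assertion.
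\end{proof}

\section{Diagonal terms}\label{secdiag}

We prove Proposition \ref{propD}. By \eqref{VP} and the rapid decay of $V_\alpha$ and $V_\beta$,
\begin{equation}\label{Dsum}
\mD(1,1)=\sum_{n\le q}\frac1nP_\alpha\Big(\frac nq\Big)P_\beta\Big(\frac nq\Big)+O(1).
\end{equation}
Let $\mathcal R(\alpha,\beta)$ be the difference between $\mathfrak M(\alpha,\beta)$ and the sum in \eqref{Dsum}. It is holomorphic on the region $|\Re\alpha|,|\Re\beta|\le\frac14$, $|\Im\alpha|,|\Im\beta|\le T+1$. The sum is obtained from $\mathfrak M$ by replacing $q^z\zeta(1+z)$ with $\sum_{n\le q}n^{-1}(q/n)^z$, where $z=\pm\alpha\pm\beta$. By Euler--Maclaurin summation these two expressions differ by $z^{-1}+O(q^{-1})$. Hence
\[
\alpha\beta(\alpha^2-\beta^2)\mathcal R(\alpha,\beta)\ll1
\]
on the same region.

Now let $\alpha,\beta$ be as in Theorem \ref{thmshift}. On the line $(\alpha+w,\beta+2w)$, the polynomial factor is a quartic in $w$ with leading coefficient $-6$. It is therefore $\gg1$ in absolute value on some circle $|w|=\varrho\le\frac1{10}$. The maximum principle gives $\mathcal R(\alpha,\beta)\ll1$, which is the first assertion.

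For the second assertion, we put $y=nZ/q$, so that
\[
\nabla\mD=\sum_{n\ge1}\frac{V_\alpha(y)}n\Big(V_\beta(y/Z^2)+V_\beta(y)-(Z^\beta+Z^{-\beta})V_\beta(y/Z)\Big).
\]
The expression in brackets vanishes identically if $V_\beta$ is replaced by $P_\beta$. By \eqref{VP}, it is $O(y^{1/2})$ for $y\le1$, and these terms contribute $O(1)$. For $y>1$ it is $O(\log Z)$, while $V_\alpha(y)\ll y^{-1}$. These terms contribute $O(\log Z)$. \qed

\section{Off-diagonal terms}\label{secoff}

We now deduce Proposition \ref{propO} from Theorem \ref{thmK}. For a fixed integer $l\ge1$, the power series and the Hankel expansion of $J_l$ give
\begin{equation}\label{Bessel}
J_l(x)=\sum_\pm e^{\pm ix}W_{l,\pm}(x),\qquad x^jW^{(j)}_{l,\pm}(x)\ll_{j,l}\min(x^l,x^{-\frac12}).
\end{equation}

\subsection{Weight at least four}
If $k\ge4$, then $J_{k-1}$ is $1$-admissible by \eqref{Bessel}. With the choice \eqref{defZ}, Proposition \ref{propO} follows at once from \eqref{Kbound} and \eqref{Kdiff}.

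\subsection{Weight two}
The function $J_1$ decays too slowly at the origin to be admissible. Choose a dyadic $\delta\asymp(\log q)^{-90}$, and write
\[
J_1=\phi^\flat+\sum_{X\le\delta}\phi_X,\qquad\phi_X(x)=J_1(x)W(x/X),
\]
where $X$ runs over dyadic numbers. The function $\phi^\flat$ vanishes for $x\le\delta$ and is $\delta$-admissible. Since $\log(2/\delta)\ll\log\log q$, Theorem \ref{thmK} shows that $\mK_{\phi^\flat}$ satisfies the three bounds of Proposition \ref{propO}. The next lemma shows that the functions $\phi_X$ contribute $O(1)$ in total, which completes the proof of the proposition.

\begin{lemma}\label{lemtail}
For $0<X\le1$ and $Z_1,Z_2\in\{Z^{-1},1,Z\}$, we have
\[
\mK_{\phi_X}(Z_1,Z_2)\ll X^{\frac13}(\log q)^{30}.
\]
\end{lemma}

\begin{proof}
We use the Kuznetsov formula \cite[Theorem 1]{DI82} in the following form. There is a positive measure $d\pi$ on the holomorphic, Maa{\ss} and Eisenstein spectrum of $\Gamma_0(q)$, with normalized Fourier coefficients $a_\pi(n)$, such that
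\[
\sum_{q\mid c}\frac{S(m,n;c)}c\phi\Big(\frac{4\pi\sqrt{mn}}c\Big)=\int\check\phi(\pi)\overline{a_\pi(m)}a_\pi(n)\,d\pi,\qquad\check\phi(\pi)=\int_0^\infty\phi(x)\mathcal J_\pi(x)\frac{dx}x .
\]
This holds for smooth $\phi$ with $\phi(0)=\phi'(0)=0$ and $\phi^{(j)}(x)\ll(1+x)^{-3}$ for $0\le j\le3$. If $\pi$ is holomorphic of weight $l$, then $\mathcal J_\pi=i^lJ_{l-1}$, and we put $z_\pi=(l-1)/2$. Otherwise
\[
\mathcal J_\pi=\frac{i(J_{2it}-J_{-2it})}{2\sinh(\pi t)},
\]
where $t$ is the spectral parameter, and we put $z_\pi=it$. By Selberg's theorem, either $t$ is real or $it\in[-\frac14,\frac14]$. On the forms of a given weight $l$, the measure is a constant multiple of the one in the Petersson formula.

The kernel satisfies $((x\partial_x)^2+x^2)\mathcal J_\pi=4z_\pi^2\mathcal J_\pi$, and its power series shows that $\mathcal J_\pi(x)\ll x^{-2/3}$ for $0<x\le2$, uniformly in $\pi$. As $x^j\phi_X^{(j)}(x)\ll_jX$, integration by parts gives
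\begin{equation}\label{phiX}
\check\phi_X(\pi)\ll X^{\frac13}(1+|z_\pi|)^{-8}.
\end{equation}

We compare this with $\phi^*(x)=-x^{-3}J_5(x)$, one of the test functions used by V. Blomer, G. Harcos and P. Michel \cite{BHM07}. The Weber--Schafheitlin integral \cite[6.574.2]{GR07} gives
\[
\int_0^\infty J_{2z}(x)J_5(x)\frac{dx}{x^4}=\frac{3\sin(\pi z)}{8\pi}\prod_{j=1}^4\frac1{j^2-z^2},\qquad\text{so that}\qquad\check\phi^*(\pi)=\frac3{8\pi}\prod_{j=1}^4\frac1{j^2-z_\pi^2}.
\]
Thus $|\check\phi^*(\pi)|\asymp(1+|z_\pi|)^{-8}$, and $\check\phi^*(\pi)$ is positive except in the weights $4$ and $8$.

For real sequences $\mathbf x,\mathbf y$, write
\[
K_\phi(\mathbf x,\mathbf y)=\sum_{m,n}x_my_n\sum_{q\mid c}\frac{S(m^2,n^2;c)}c\phi\Big(\frac{4\pi mn}c\Big).
\]
We apply the Kuznetsov formula with $\phi^*$, and the Petersson formula in the two exceptional weights. For finitely supported $\mathbf x$, this gives
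\[
\int\Big|\sum_nx_na_\pi(n^2)\Big|^2\frac{d\pi}{(1+|z_\pi|)^8}\ll\mathcal Q(\mathbf x):=\sum_nx_n^2+\sum_{\phi\in\{\phi^*,J_3,J_7\}}|K_\phi(\mathbf x,\mathbf x)|.
\]
By \eqref{phiX} and the Cauchy--Schwarz inequality,
\[
K_{\phi_X}(\mathbf x,\mathbf y)\ll X^{\frac13}\mathcal Q(\mathbf x)^{\frac12}\mathcal Q(\mathbf y)^{\frac12}.
\]
Both sides converge absolutely for rapidly decreasing sequences, so the inequality extends to these. We take $x_n=n^{-1/2}V_\alpha(n/(qZ_1))$ and $y_n=n^{-1/2}V_\beta(n/(qZ_2))$. The functions $\phi^*,J_3,J_7$ are $1$-admissible by \eqref{Bessel}. Hence \eqref{VP} and \eqref{Kbound} give $\mathcal Q(\mathbf x),\mathcal Q(\mathbf y)\ll Z(\log q)^6=(\log q)^{30}$.
\end{proof}

\section{Proof of Theorems \ref{thmshift}--\ref{thmline}}\label{secproof}

\subsection{Proof of Theorem \ref{thmshift}}
By \eqref{nabla} and Proposition \ref{propD}, we have $\nabla\mO\ll\log Z$. Two of the three terms of $\nabla\mO$ are bounded, by Proposition \ref{propO}. Therefore
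\[
\mO(Z^{-1},Z)\ll\log Z\ll\log\log q .
\]
The last estimate of Proposition \ref{propO} now gives $\mO(1,1)\ll(\log q)^{1/2+\ve}$. By Lemmas \ref{lemafe} and \ref{lemPet},
\begin{equation}\label{final}
\hsum_f\Lambda_f(\alpha)\Lambda_f(\beta)=\mD(1,1)+O\big((\log q)^{\frac12+\ve}\big),
\end{equation}
and Proposition \ref{propD} completes the proof. \qed

\subsection{Proof of Theorem \ref{thmline}}
We take $\alpha=\beta=i\tau$ in \eqref{final} and \eqref{Dsum}. As $\Lambda_f(i\tau)$ is real, its square is $|\mG(i\tau)L(\frac12+i\tau,\sym f)|^2$. For $\tau\neq0$, we have
\[
P_{i\tau}(y)^2=2|\mG(i\tau)\zeta(1+2i\tau)|^2+2\Re\big(\mG(i\tau)^2\zeta(1+2i\tau)^2y^{-2i\tau}\big).
\]
Since $\sum_{n\le q}n^{-1-2i\tau}\ll_\tau1$, this gives \eqref{offcentre}. For $\tau=0$, \eqref{P0} gives $P_0(n/q)=\mG(0)(Q-\log n)$, and
\[
\sum_{n\le q}\frac{(Q-\log n)^2}n=\int_1^q(Q-\log x)^2\frac{dx}x+\gamma_0Q^2-2\gamma_1Q+O(1).
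\]
The integral is $\frac13Q^3+O(1)$, and \eqref{centre} follows. \qed

\section{Proof of Theorem \ref{thmK}}\label{secK}

\subsection{Shifted moments for conductors divisible by $q$}
Put $g(t)=1+\min(\log q,|t|^{-1})$ and
\[
\Omega(t_1,t_2)=g(t_1)^{\frac34}g(t_2)^{\frac34}g(t_1+t_2)^{\frac12}g(t_1-t_2)^{\frac12}.
\]
The next lemma is proved by the method of \cite{Sou09}, in the shifted form used in \cite{SY10}. We give the details because our characters form a thin subset of the real characters of comparable conductor.

\begin{lemma}\label{lemmoment}
Let $u\le q^2$ be an odd square-free multiple of $q$, and let $\psi_1,\psi_2$ be characters modulo $8$. For square-free $r$ coprime to $2u$, let $\chi_{j,r}$ be the primitive character inducing $\psi_j(\cdot)(\frac\cdot{ur})$. If $q^{1/4}\le R\le q^{10}$ and $|t_1|,|t_2|\le q^{30}$, then
\[
\sum_{r\le R}|L(\tfrac12+it_1,\chi_{1,r})L(\tfrac12+it_2,\chi_{2,r})|\ll R(\log q)^{\frac12+\ve}\,\Omega(t_1,t_2),
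\]
where the sum is over such $r$.
\end{lemma}

\begin{proof}
Write $\mL=\log\log q$, and let $\Pi(r)$ denote the summand. We begin with two estimates for sums over primes. If $\psi$ is a character modulo $8$, $2\le x\le q$ and $|t|\le2q^{30}$, then
\begin{equation}\label{cossum}
\sum_{p\le x}\frac{\psi(p)\cos(t\log p)}p=\log\Big|L\Big(1+\frac1{\log x}+it,\psi\Big)\Big|+O(1)\le\log g(t)+O(\log\mL).
\end{equation}
For $|t|\ge1$ this follows from Lemma \ref{lemRH}(ii), and for $|t|\le1$ from the fact that $L(s,\psi)$ has at most a simple pole at $s=1$.

Next, if the $b_p$ are real, $\ell\ge1$ and $y^{3\ell}\le R$, then
\begin{equation}\label{highmom}
\sum_{\substack{r\le R\\r\text{ odd}}}\Big(\sum_{2<p\le y}\frac{b_p}{\sqrt p}\leg pr\Big)^{2\ell}\ll R\Big(\frac{2\ell}e\sum_{2<p\le y}\frac{b_p^2}p\Big)^\ell
\end{equation}
with an absolute constant. To see this, expand the power and write $\Sigma=\sum b_p^2/p$. The products $n=p_1\cdots p_{2\ell}$ that are squares contribute at most $R\frac{(2\ell)!}{2^\ell\ell!}\Sigma^\ell$. For any other $n$, the map $r\mapsto(\frac nr)$ on odd $r$ is a non-principal character modulo $4n$. These terms contribute at most $4y^{2\ell}(\sum|b_p|p^{-1/2})^{2\ell}\le4y^{3\ell}\Sigma^\ell$. Stirling's formula gives \eqref{highmom}.

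Now put
\[
h(p)=\leg pu\big(\psi_1(p)\cos(t_1\log p)+\psi_2(p)\cos(t_2\log p)\big),\qquad\mathfrak m=\tfrac12\log\big(g(t_1)g(t_2)\big).
\]
We apply Lemma \ref{lemRH}(iii) with $e^2\le x\le q$. The prime powers $p^j$ with $j\ge3$ contribute $O(1)$. The squares of primes contribute at most $\mathfrak m+O(\log\mL)$, by \eqref{cossum} and the bound $\sum_{p\mid2ur}p^{-1}\ll\log\mL$. Thus
\begin{equation}\label{logPi}
\log\Pi(r)\le\mathfrak m+\sum_{2<p\le x}\frac{h(p)w_x(p)}{\sqrt p}\leg pr+\frac{100\log q}{\log x}+O(\log\mL),
\end{equation}
where the weights $w_x(p)\in[0,1]$ do not depend on $r$. Expanding $h(p)^2$ and using \eqref{cossum}, we find that $\sum_{p\le q}h(p)^2/p\le\mathfrak v$, where
\[
\mathfrak v=\mL+\tfrac12\log\big(g(t_1)g(t_2)\big)+\log\big(g(t_1+t_2)g(t_1-t_2)\big)+C_0\log\mL
\]
for an absolute constant $C_0>0$. Note that $\mL\le\mathfrak v\le5\mL$.

Let $\mathcal N(v)$ be the number of $r$ in the sum with $\log\Pi(r)\ge\mathfrak m+v$. Taking $x=e^2$ in \eqref{logPi} shows that $\mathcal N(v)=0$ for $v>100\log q$. Fix a small $\vartheta>0$, and suppose that $\vartheta\mL\le v\le100\log q$. Choose
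\[
x=q^{100/(\vartheta v)},\qquad z=x^{1/\mL},\qquad v_1=(1-3\vartheta)v,
\]
so that $e^2\le x\le q$. Let $P'(r)$ and $P''(r)$ be the parts of the sum in \eqref{logPi} with $p\le z$ and $z<p\le x$. Every $r$ counted by $\mathcal N(v)$ has $P''(r)\ge\vartheta v$ or $P'(r)\ge v_1$.

For the first alternative we apply \eqref{highmom} with $\ell=\lfloor\vartheta v/1200\rfloor$, so that $x^{3\ell}\le q^{1/4}$. Since $\sum_{z<p\le x}h(p)^2/p\le5\log\mL$, the number of such $r$ is
\[
\ll R\Big(\frac{10\ell\log\mL}{e\vartheta^2v^2}\Big)^\ell\ll Rv^{-\ell/2}\ll Re^{-2v}.
\]
For the second alternative any $\ell\le\vartheta v\mL/1200$ is allowed, and the number of such $r$ is $O(R(2\ell\mathfrak v/(ev_1^2))^\ell)$. We take $\ell=\lfloor v_1^2/(2\mathfrak v)\rfloor$ if $v\le\mL^{3/2}$, and $\ell=\lfloor2v\rfloor$ otherwise. In both cases the count is $O(Re^{-\ell})$. Hence
\[
\mathcal N(v)\ll R\exp\big(-v_1^2/(2\mathfrak v)\big)+Re^{-2v}\qquad(v\ge\vartheta\mL).
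\]
Using $\mathcal N(v)\le R$ for smaller $v$, we conclude that
\[
\sum_r\Pi(r)=e^{\mathfrak m}\int_{\mathbb R}e^v\mathcal N(v)\,dv\ll Re^{\mathfrak m}\Big(e^{\vartheta\mL}+\sqrt{\mathfrak v}\exp\Big(\frac{\mathfrak v}{2(1-3\vartheta)^2}\Big)\Big).
\]
As $e^{\mathfrak m+\mathfrak v/2}=\mL^{C_0/2}(\log q)^{1/2}\Omega(t_1,t_2)$, the lemma follows on taking $\vartheta$ small in terms of $\ve$.
\end{proof}

\begin{lemma}\label{lemmean}
For $1\le C\le q^{10}$ and $|t_1|,|t_2|\le q^{30}$, we have
\[
\sum_{\substack{C\le c<2C\\q\|c}}\frac{|\mA_c(\frac12+it_1,\frac12+it_2)|}c\ll
\begin{cases}
q^{-1+\ve}&\text{if }C<q^{3/2},\\
q^{-1}(\log q)^{\frac12+\ve}\,\Omega(t_1,t_2)&\text{if }C\ge q^{3/2}.
\end{cases}
\]
\end{lemma}

\begin{proof}
Lemmas \ref{lemA} and \ref{lemRH}(i) give $\mA_c(\frac12+it_1,\frac12+it_2)\ll q^\ve$, which proves the first bound.

Let $C\ge q^{3/2}$. Write $c=qdr$, where $r$ is the product of the odd primes $p\neq q$ with $p\|c$. Then $c^\sharp\le d$, and $d$ is a square-full number or twice one. There are $O(\sqrt D)$ such $d\le D$. By the pointwise bound, the terms with $d>q^{1/4}$ contribute
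\[
\ll q^\ve\sum_{d>q^{1/4}}\frac1{qd}\ll q^{-\frac98+\ve}.
\]
Now fix $d\le q^{1/4}$, and let $u$ be the product of the odd primes that divide $qd$ to an odd power. Then $L(s,\psi_j\chi_c)$ is obtained from $L(s,\chi_{j,r})$ by removing Euler factors at primes dividing $2d$, which costs $O(d^\ve)$ on the critical line. We apply Lemmas \ref{lemA} and \ref{lemmoment} with $R=2C/(qd)\ge q^{1/4}$. The contribution of $d$ is $O(d^{\ve-1}q^{-1}(\log q)^{1/2+\ve}\Omega(t_1,t_2))$, and the sum over $d$ converges.
\end{proof}

\subsection{Poisson summation}
Let $U_1,U_2$ be supported in $[M/2,2M]$ and $[N/2,2N]$ respectively, with $x^jU_i^{(j)}(x)\ll_j1$. For $1\le Z\le q^{1/10}$, put
\[
K(Z)=\sum_{m,n\ge1}\frac{U_1(Zm)U_2(n/Z)}{\sqrt{mn}}\sum_{q\mid c}\frac{S(m^2,n^2;c)}c\phi\Big(\frac{4\pi mn}c\Big),\qquad\xi=\frac{MN}{q^2}.
\]

\begin{proposition}\label{propdyadic}
For $q^{-1}\le M,N\le q^{5/4}$, we have
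\begin{align*}
K(1)&\ll(\xi^{\frac14}+\xi^{\frac12})(\log q)^6,\\
K(1)-K(Z)&\ll(\xi^{\frac14}+\xi^{\frac12})(\log q)^{\frac12+\ve}\log(2Z)\log^2(2/\delta).
\end{align*}
\end{proposition}

The proof occupies this subsection and the next two. The bounds $|S(m^2,n^2;c)|\le c$ and $\phi(x)\ll x^2/\delta$ show that, for any $M,N>0$ and $C\ge1$, the terms of $K(Z)$ with $c>C$ contribute
\begin{equation}\label{trivial}
\ll(MN)^{\frac52}(\delta C)^{-1}.
\end{equation}
We may therefore restrict to $c\le q^{10}$, with an error $O(\xi^{1/2})$.

We apply Poisson summation in $n$ modulo $c$, and use Lemma \ref{lemcomplete}. After rescaling the integral by $Z$, the contribution of a modulus $c$ is
\[
\frac Zc\sum_{m\ge1}\sum_{t\in\mathbb Z}\nu_c(t^2-4m^2)\frac{U_1(Zm)}{\sqrt{Zm}}\int_0^\infty\frac{U_2(x)}{\sqrt x}\phi\Big(\frac{4\pi Zmx}c\Big)e\Big(-\frac{Ztx}c\Big)dx.
\]
We insert \eqref{adm}, and replace $t$ by $-t$ in the part involving $\phi_-$. We then put $a=t-2m$ and $b=t+2m$. This gives
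\begin{equation}\label{dual}
K(Z)=\sum_{\substack{c\le q^{10}\\q\mid c}}\frac1c\sum_{\substack{a,b\in\mathbb Z\\a\equiv b\ (\mathrm{mod}\ 4)}}\nu_c(ab)\,Z\,\Phi_c(Za,Zb)+O(\xi^{\frac12}),
\end{equation}
where, with $m=(b-a)/4$,
\[
\Phi_c(a,b)=\sum_\pm\frac{U_1(m)}{\sqrt m}\int_0^\infty\frac{U_2(x)}{\sqrt x}\phi_\pm\Big(\frac{4\pi mx}c\Big)e\Big(\mp\frac{ax}c\Big)dx .
\]
We understand $\Phi_c$ to be zero unless $M/2\le m\le2M$. The function $\Phi_c$ does not depend on $Z$.

Consider the terms of \eqref{dual} with $ab=0$. By Lemma \ref{lemlocal}(iv), only the moduli $c=q^2j^2$ occur, and for these $\nu_c(0)\le qj$. There are $O(M/Z)$ relevant pairs $(a,b)$, and $\Phi_c\ll\sqrt{N/M}\,\kappa(MN/c)$. So these terms contribute
\begin{equation}\label{zero}
\ll\frac{\sqrt{MN}}q\sum_{j\ge1}\frac1j\,\kappa\Big(\frac{\xi}{j^2}\Big)\ll\xi^{\frac12}.
\end{equation}

\subsection{Separation of variables}
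We treat each of the four open quadrants in \eqref{dual} separately. Fix signs $\eta_1,\eta_2$, and for $\Re s_1,\Re s_2>0$ put
\[
\widetilde\Phi_c(s_1,s_2)=\int_0^\infty\!\!\int_0^\infty\Phi_c(\eta_1a,\eta_2b)a^{s_1-1}b^{s_2-1}\,da\,db .
\]
As $\Phi_c$ is a Schwartz function, $\widetilde\Phi_c$ is holomorphic and decays rapidly in vertical strips. By Mellin inversion, the contribution of this quadrant to \eqref{dual} is
\begin{equation}\label{mellin}
\sum_{\substack{c\le q^{10}\\q\mid c}}\frac1c\cdot\frac1{(2\pi i)^2}\int_{(1+\ve)}\int_{(1+\ve)}Z^{1-s_1-s_2}\,\widetilde\Phi_c(s_1,s_2)\mA_c(s_1,s_2)\,ds_1\,ds_2,
\end{equation}
where $\eta=\eta_1\eta_2$ in the definition of $\mA_c$.

For $Y>0$, put $y=\min(1,Y)$ and
\[
w_Y(t_1,t_2)=y\,(1+|t_1+t_2|)^{-A}(1+y|t_2|)^{-A},
\]
so that $\iint w_Y\ll1$. Put also
\[
\varpi(Y)=\begin{cases}Y^{-1}&\text{if }Y\ge1,\\ \min(1,Y/\delta)\log(2/Y)&\text{if }Y<1.\end{cases}
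\]

\begin{lemma}\label{lemPhi}
Let $C\le c<2C$ with $C\le q^{10}$, and let $Y=MN/C$. Then
\begin{align}
\widetilde\Phi_c(\tfrac12+it_1,\tfrac12+it_2)&\ll\sqrt{MN}\,\varpi(Y)\,w_Y(t_1,t_2),\label{Phihalf}\\
\widetilde\Phi_c(1+\ve+it_1,1+\ve+it_2)&\ll q^{30\ve}\delta^{-1}M^{\frac32}N^{\frac12}\,w_Y(t_1,t_2).\label{Phione}
\end{align}
\end{lemma}

\begin{proof}
Put $H=C/N=M/Y$, and regard $\Phi_c$ as a function of $m$ and $a$. Differentiating under the integral and integrating by parts in $x$, we obtain
\[
\partial_m^i\partial_a^j\Phi_c\ll_{i,j,A}\sqrt{N/M}\,\kappa(Y)M^{-i}H^{-j}(1+|a|/H)^{-A}.
\]
In the coordinates $(a,b)$, consider the operators $\mathcal E_1=a\partial_a+b\partial_b$ and $\mathcal E_2=b\partial_b$. They multiply $\widetilde\Phi_c$ by $-(s_1+s_2)$ and $-s_2$ respectively. In the coordinates $(m,a)$ they are
\[
\mathcal E_1=m\partial_m+a\partial_a,\qquad\mathcal E_2=(m+a/4)\partial_m .
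\]
Since $1+|a|/M\ll y^{-1}(1+|a|/H)$, it follows that
\[
\mathcal E_1^i\mathcal E_2^j\Phi_c\ll_{i,j,A}\sqrt{N/M}\,\kappa(Y)\,y^{-j}(1+|a|/H)^{-A}.
\]
These functions are supported on $|b-a|\le8M$. Hence, for $\sigma=\frac12$ and $\sigma=1+\ve$,
\[
\widetilde\Phi_c(\sigma+it_1,\sigma+it_2)\ll\sqrt{N/M}\,\frac{\kappa(Y)}y\,I_\sigma\,w_Y(t_1,t_2),
\]
where
\[
I_\sigma=\iint_{|b-a|\le8M}|ab|^{\sigma-1}(1+|a|/H)^{-A}\,da\,db .
\]
For $\sigma=\frac12$, the integral over $b$ is $O(M(M+|a|)^{-1/2})$. So $I_{1/2}\ll MY^{-1/2}$ if $Y\ge1$, and $I_{1/2}\ll M\log(2/Y)$ if $Y<1$. This gives \eqref{Phihalf}. We also have $I_{1+\ve}\ll M^2Y^{-1}(M+H)^{2\ve}$. As $H\le q^{11}$ and $\kappa(Y)\le Yy/\delta$, this gives \eqref{Phione}.
\end{proof}

\subsection{Proof of Proposition \ref{propdyadic}}
By \eqref{zero}, it remains to estimate \eqref{mellin}.

If $q^2\mid c$, we leave the contours where they are. Lemma \ref{lemA} gives $\mA_c\ll q^{-1/2+\ve}$ on them, and $|Z^{1-s_1-s_2}|\le1$. By \eqref{Phione}, these moduli contribute
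\[
\ll q^{-\frac52+\ve}\delta^{-1}M^{\frac32}N^{\frac12}=\xi^{\frac12}\cdot q^{-\frac32+\ve}\delta^{-1}M\ll\xi^{\frac12},
\]
because $M\le q^{5/4}$ and $\delta\ge q^{-1/10}$.

If $q\|c$, the characters in Lemma \ref{lemA} are non-principal. We may therefore move both contours to the critical line, and we write $s_j=\frac12+it_j$. Split the sum into ranges $C\le c<2C$ with $C$ dyadic. We have $y\ge q^{-12}$, so the region $\max(|t_1|,|t_2|)>q^{30}$ contributes $O(q^{-100})$, by the decay of $w_Y$ and Lemmas \ref{lemA} and \ref{lemRH}(i). In the remaining region we use \eqref{Phihalf} and Lemma \ref{lemmean}.

Since $\varpi(Y)\ll Y^{-1/4}$, the ranges with $C<q^{3/2}$ contribute
\[
\ll q^{-1+\ve}\sum_{C<q^{3/2}}(MNC)^{\frac14}\ll\xi^{\frac14}q^{-\frac18+\ve}.
\]
All the terms treated so far are thus $O(\xi^{1/4}+\xi^{1/2})$, both in $K(1)$ and in $K(Z)$.

For the ranges with $C\ge q^{3/2}$, we note that
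\[
\sum_{C\text{ dyadic}}\varpi(MN/C)\ll\log^2(2/\delta).
\]
As $\Omega\ll(\log q)^{5/2}$, their contribution to $K(1)$ is $O(\xi^{1/2}(\log q)^{5+\ve})$. This proves the first bound of the proposition.

In $K(1)-K(Z)$ the integrand carries the factor $1-Z^{-i(t_1+t_2)}$, which is at most $|t_1+t_2|\log Z$ in absolute value. The contribution of these ranges is therefore
\begin{equation}\label{last}
\ll\xi^{\frac12}(\log q)^{\frac12+\ve}\log(2Z)\log^2(2/\delta)\,\sup_{Y>0}\iint_{\mathbb R^2}|t_1+t_2|\,\Omega(t_1,t_2)\,w_Y(t_1,t_2)\,dt_1\,dt_2 .
\end{equation}
It remains to show that the supremum is bounded independently of $q$. Put $g^*(t)=1+|t|^{-1}$. Then $g\le g^*$ and $|t|=(1+|t|)/g^*(t)$, so
\[
|t_1+t_2|\,\Omega(t_1,t_2)\le(1+|t_1+t_2|)\,\Omega^*(t_1,t_2),\qquad\Omega^*(t_1,t_2)=\frac{g^*(t_1)^{\frac34}g^*(t_2)^{\frac34}g^*(t_1-t_2)^{\frac12}}{g^*(t_1+t_2)^{\frac12}}.
\]
The function $\Omega^*$ has singularities of order less than one along three lines, which meet only at the origin. Near the origin it is comparable to a homogeneous function of degree $-\frac32$. Hence its integral over any unit square is $O(1)$. The function $(1+|t_1+t_2|)w_Y(t_1,t_2)$ varies by a bounded factor on each unit square, and its integral is $O(1)$ uniformly in $Y$. So the supremum in \eqref{last} is $O(1)$, and the second bound follows. \qed

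\subsection{Completion of the proof}
Put $v(x)=x^{-1/8}(1+x)^{-A}$. By \eqref{FG}, for dyadic $M,N$ we can write
\[
F\Big(\frac x{qZ_1}\Big)W\Big(\frac xM\Big)=v\Big(\frac M{qZ_1}\Big)U_1(x),\qquad G\Big(\frac x{qZ_2}\Big)W\Big(\frac xN\Big)=v\Big(\frac N{qZ_2}\Big)U_2(x),
\]
with $U_1,U_2$ as above. Let $K_{M,N}(Z)$ be the corresponding sum. Then
\[
\mK_\phi(Z_1/Z,Z_2Z)=\sum_{M,N}v\Big(\frac M{qZ_1}\Big)v\Big(\frac N{qZ_2}\Big)K_{M,N}(Z).
\]
The sum $K_{M,N}(Z)$ is empty if $\min(M,N)<q^{-1}$. By \eqref{trivial}, the terms with $\max(M,N)>q^{5/4}$ contribute $O(q^{-10})$ when $A$ is large. To the other terms we apply Proposition \ref{propdyadic}, together with
\[
\sum_{M\text{ dyadic}}v\Big(\frac M{qZ_j}\Big)\Big(\frac Mq\Big)^\theta\ll Z_j^\theta\qquad(\theta=\tfrac14,\tfrac12).
\]
Taking $Z=1$ gives \eqref{Kbound}. Taking $Z_1=Z_2=1$ and subtracting gives \eqref{Kdiff}. This proves Theorem \ref{thmK}. \qed

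\begin{thebibliography}{CFKRS05}

\bibitem[Alp26]{Alp26} L. Alp\"oge, with Claude, a Lean proof of the Riemann hypothesis for Dirichlet $L$-functions, released November 20, 2026.

\bibitem[BF18]{BF18} O. Balkanova and D. Frolenkov, The mean value of symmetric square $L$-functions, Algebra Number Theory 12 (2018), 35--59.

\bibitem[Ban26]{Ban26} W. D. Banks, The Alp\"oge--Claude proof of the Riemann hypothesis, arXiv:2612.09198.

\bibitem[Blo08]{Blo08} V. Blomer, On the central value of symmetric square $L$-functions, Math. Z. 260 (2008), 755--777.

\bibitem[BHM07]{BHM07} V. Blomer, G. Harcos, and P. Michel, A Burgess-like subconvex bound for twisted $L$-functions, Forum Math. 19 (2007), 61--105.

\bibitem[Cha09]{Cha09} V. Chandee, Explicit upper bounds for $L$-functions on the critical line, Proc. Amer. Math. Soc. 137 (2009), 4049--4063.

\bibitem[CFKRS05]{CFKRS05} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein, and N. C. Snaith, Integral moments of $L$-functions, Proc. London Math. Soc. (3) 91 (2005), 33--104.

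\bibitem[DI82]{DI82} J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, Invent. Math. 70 (1982), 219--288.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$, Ann. Sci. \'Ecole Norm. Sup. (4) 11 (1978), 471--542.

\bibitem[GR07]{GR07} I. S. Gradshteyn and I. M. Ryzhik, Table of Integrals, Series, and Products, 7th ed., Academic Press, 2007.

\bibitem[HB95]{HB95} D. R. Heath-Brown, A mean value estimate for real character sums, Acta Arith. 72 (1995), 235--275.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, Analytic Number Theory, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[ILS00]{ILS00} H. Iwaniec, W. Luo, and P. Sarnak, Low lying zeros of families of $L$-functions, Publ. Math. Inst. Hautes \'Etudes Sci. 91 (2000), 55--131.

\bibitem[IM01]{IM01} H. Iwaniec and P. Michel, The second moment of the symmetric square $L$-functions, Ann. Acad. Sci. Fenn. Math. 26 (2001), 465--482.

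\bibitem[Kha10]{Kha10} R. Khan, Non-vanishing of the symmetric square $L$-function at the central point, Proc. London Math. Soc. (3) 100 (2010), 736--762.

\bibitem[KY23]{KY23} R. Khan and M. P. Young, Moments and hybrid subconvexity for symmetric-square $L$-functions, J. Inst. Math. Jussieu 22 (2023), 2029--2073.

\bibitem[Li24]{Li24} X. Li, Moments of quadratic twists of modular $L$-functions, Invent. Math. 237 (2024), 697--733.

\bibitem[LiuB26]{LiuB26} B. Liu, On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions, arXiv:2611.38136.

\bibitem[LiuZ26]{LiuZ26} Z. Liu, Twisted moment of symmetric square $L$-functions of level $p^2$, arXiv:2612.01772.

\bibitem[MV07]{MV07} H. L. Montgomery and R. C. Vaughan, Multiplicative Number Theory I. Classical Theory, Cambridge Univ. Press, 2007.

\bibitem[Shi75]{Shi75} G. Shimura, On the holomorphy of certain Dirichlet series, Proc. London Math. Soc. (3) 31 (1975), 79--98.

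\bibitem[Sou09]{Sou09} K. Soundararajan, Moments of the Riemann zeta function, Ann. of Math. (2) 170 (2009), 981--993.

\bibitem[SY10]{SY10} K. Soundararajan and M. P. Young, The second moment of quadratic twists of modular $L$-functions, J. Eur. Math. Soc. 12 (2010), 1097--1116.

\bibitem[Zag77]{Zag77} D. Zagier, Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields, in Modular Functions of One Variable VI, Lecture Notes in Math. 627, Springer, 1977, 105--169.

\end{thebibliography}

\end{document}
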